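\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Carpets that attain their conformal dimension]{Self-similar Sierpi\'nski carpets that attain their conformal dimension}
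\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard Sierpi\'nski carpet and its Cartesian powers were recently shown not to attain their conformal dimension. We prove that the opposite behavior is typical in a natural class of self-similar carpets. Divide the unit square into an $L\times L$ grid, remove $N\geq2$ well-separated square blocks, and iterate. As $L\to\infty$, the proportion of these carpets that attain their Ahlfors regular conformal dimension, and are quasisymmetric to Loewner spaces, tends to one. The condition that we need is the absence of a mirror symmetry whose axis avoids the holes. The attaining metric is built from a single nonlinear harmonic function, which we control at all scales by homogenization and conformal slit mappings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
How far can the dimension of a metric space be lowered by a quasisymmetric change of metric? If only Ahlfors regular metrics are allowed, the infimum is called the \emph{Ahlfors regular conformal dimension} \cite{Pansu,BP03}. We shorten this to \emph{conformal dimension}. The \emph{attainment problem} is to decide whether an optimal metric exists. For self-similar spaces with enough curves, an optimal metric is a Loewner metric in the sense of Heinonen and Koskela \cite{HK}, so a positive answer makes the analytic theory of quasiconformal maps available. Bonk and Kleiner raised the problem for the standard Sierpi\'nski carpet \cite[Problem 6.2]{BK05}. Kleiner conjectured a positive answer for all self-similar spaces with the combinatorial Loewner property \cite[Conjecture 7.5]{Kleiner}.

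The recent answers have been negative. Anttila and Eriksson-Bique disproved Kleiner's conjecture \cite{AEB24}, and then showed that the Cartesian powers of the standard carpet, from the second on, do not attain their conformal dimension \cite{AEB26}. Non-attainment for the standard carpet itself was proved by Chen, Jiao and Qiu \cite{CJQ} and by Wang, Wen and Zhou \cite{WWZ}.

The known fractals with a positive answer have a special structure. They include boundaries of Fuchsian buildings \cite{BP99}, certain Laakso-type spaces \cite{AEBR}, and the thin Loewner carpets of Cheeger and Eriksson-Bique \cite{CEB}. The latter are obtained by first constructing a Loewner space and then embedding it in the plane. The direct approach starts from a given planar carpet and looks for its Loewner metric, and it is described in \cite[Section 1]{CEB} as seemingly very difficult. To our knowledge, no self-similar carpet obtained by removing squares from a grid has been shown to attain its conformal dimension. The results above might suggest that none does.

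\subsection{Main result}
A \emph{pattern} is a finite non-empty family $\cP$ of closed axis-parallel squares in $(0,1)^2$. We write $\cP+\Z^2$ for the family of their integer translates. The pattern is \emph{separated} if the distance between any two distinct squares of $\cP+\Z^2$ exceeds three times the largest side length in $\cP$. A \emph{free mirror} of $\cP$ is a line that meets no square of $\cP+\Z^2$ and whose reflection permutes these squares.

A pattern is \emph{$L$-adic} if all its vertices lie in $L^{-1}\Z^2$. A separated $L$-adic pattern defines a self-similar Sierpi\'nski carpet $\K(\cP,L)$ in the usual way. We divide $[0,1]^2$ into $L^2$ congruent squares, discard those covered by $\cP$, and repeat the same operation in each remaining square.

\begin{theorem}\label{thm:main}
Let $\cP$ be a separated pattern with no free mirror. There are $\delta>0$ and $L_0$ with the following property. If $L\geq L_0$ and $\cP'$ is an $L$-adic pattern obtained by moving the vertices of $\cP$ by at most $\delta$, then $\K(\cP',L)$ attains its conformal dimension $Q$ and is quasisymmetric to a $Q$-Loewner space. Moreover, $2-Q$ is comparable to $1/\log L$, with constants depending only on $\cP$.
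\end{theorem}

No symmetry is assumed. A pattern with one square always has a free mirror, but for two or more squares a free mirror is exceptional.

\begin{corollary}\label{cor:generic}
Fix $N\geq2$. Among the separated $L$-adic patterns $\cP$ with $N$ squares, the proportion for which $\K(\cP,L)$ attains its conformal dimension and is quasisymmetric to a Loewner space tends to $1$ as $L\to\infty$.
\end{corollary}

For a concrete example, take the two squares
\[
[\tfrac1{10},\tfrac2{10}]\times[\tfrac1{10},\tfrac2{10}]\quad\text{and}\quad[\tfrac5{10},\tfrac6{10}]\times[\tfrac3{10},\tfrac4{10}].
\]
This pattern is separated. The linear part of a mirror symmetry would be a horizontal, vertical or diagonal reflection sending the difference $d=(\frac25,\frac15)$ of the centers to $\pm d$ modulo $\Z^2$. There is no such reflection. Hence the carpet attains its conformal dimension whenever $L$ is a large multiple of $10$.

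\subsection{Main techniques}
Murugan and Shimizu \cite{MuruganShimizu} and Anttila and Eriksson-Bique \cite{AEB26} relate the Hausdorff measure of a hypothetical optimal metric to energy measures. We use this relation in the constructive direction. We produce a harmonic function $H$ on the carpet, for the critical exponent $Q$, and set
\begin{equation}\label{eq:rho}
\rho(x,y):=\inf\{\osc_\gamma H:\gamma\text{ is a continuum in the carpet containing }x,y\}.
\end{equation}
Two estimates make $\rho$ optimal. The first is \emph{doubling} of the oscillation of $H$ on balls. The second is \emph{non-collapsing}: the oscillation of $H$ on any continuum is comparable to its oscillation on a ball of the same size. In \cite{CJQ,WWZ}, an estimate of the second kind is derived from attainment and then contradicted by means of a reflection.

Both estimates are proved by the compactness method of Avellaneda and Lin \cite{AL87}. As $L\to\infty$, consecutive generations of holes have very different sizes, and the critical exponent tends to $2$. Thus, at every location and scale, the harmonic function and its conjugate are close to a conformal map onto a slit domain, up to linear changes of coordinates.

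Several tools are borrowed. Kwapisz \cite{Kwapisz} proposed using a potential and its conjugate to map the standard carpet onto a slit carpet. Oscillation bounds from primal and dual cutoff functions appear in \cite{CJQ}, and degree arguments for conjugate pairs in \cite{WWZ}. For univalence in linear homogenization, see \cite{AN}. Our identification of the limit equation is a topological form of Tartar's method of oscillating test functions \cite{Tartar}. The control of anisotropy is in the spirit of \cite{BHHW}.

\subsection{Sketch of the proof}
Doubling follows from a distortion theorem for slit maps. Suppose that non-collapsing fails. We then find continua on which the harmonic functions are almost constant, and we look at them on two consecutive scales.

On the finer scale, the continuum is a level curve of a periodic slit map, and it must avoid crossing all the slits. Only finitely many directions allow this. By connectedness, the direction does not change along the continuum, so the continuum looks straight on the coarser scale. On that scale it is again a level curve of a periodic slit map. The Schwarz reflection principle now turns this straight level curve into a free mirror.

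\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes notation and introduces harmonic pairs. Section \ref{sec:slit} treats the linear limit problem, and Section \ref{sec:hom} proves convergence to it. Doubling and non-collapsing are established in Section \ref{sec:blow}. Theorem \ref{thm:main} and Corollary \ref{cor:generic} are proved in Section \ref{sec:attain}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation}
We write $B(x,r):=x+[-r,r]^2$ and $I:=[0,1]^2$. Rotation by $\pi/2$ is denoted by $J$, and $\xi\wedge\eta:=\xi_1\eta_2-\xi_2\eta_1$, so that $\xi\wedge J\eta=\xi\cdot\eta$. Periodic means $\Z^2$-periodic, and $p':=p/(p-1)$.

The pattern $\cP$ of Theorem \ref{thm:main} is fixed until the proof of that theorem is complete. A triple $(\cP',L,p)$ is \emph{$\delta$-close} if $\cP'$ is $L$-adic, its vertices are within $\delta$ of those of $\cP$, $L\geq1/\delta$, and $2-\delta\leq p\leq2$. The number $\delta$ is always small. An \emph{approximating sequence} is a sequence of $\delta_k$-close triples with $\delta_k\to0$. Along such a sequence we often omit the index $k$, and we pass to subsequences without changing notation.

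\subsection{Pre-carpets}
Given a triple, let $\Omega_0:=\R^2$, let $\Omega_1$ be the complement of the interiors of the squares in $\cP'+\Z^2$, and put
\[
\Omega_n:=\bigcap_{0\leq j<n}L^{-j}\Omega_1\quad(1\leq n\leq\infty),\qquad\K:=I\cap\Omega_\infty=\K(\cP',L).
\]
Thus $\Omega_n=\Omega_j\cap L^{-j}\Omega_{n-j}$ for $0\leq j\leq n$. The \emph{holes} of $\Omega_n$ are the components of its complement. They are open squares with disjoint closures. A \emph{cell of level $j$} is a closed square of the grid $L^{-j}\Z^2$ contained in $\Omega_j$. The boundary of a cell lies in $\Omega_\infty$. By detouring segments around holes, we see that $\Omega_n$ and $\K$ are $2$-quasiconvex.

Call a set \emph{simple} if it is the plane, a closed half-plane, or the complement of an open quadrant, with axis-parallel boundary. The holes of $\Omega_j$ have sides and mutual distances at least a constant multiple of $L^{1-j}$. Hence there is $c_0=c_0(\cP)\in(0,1)$ such that
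\begin{equation}\label{eq:simple}
\Omega_j\text{ agrees with a simple set in }B(x,3c_0L^{1-j})\text{ for every }x\in\Omega_j.
\end{equation}
We also take $c_0$ smaller than the distance from the squares of $\cP'$ to $\partial I$.

\subsection{Conformal dimension and Loewner spaces}
A metric $\rho$ on $\K$ is \emph{quasisymmetric} to the Euclidean metric if $\rho(x,y)/\rho(x,z)\leq\eta(|x-y|/|x-z|)$ for some homeomorphism $\eta$ of $[0,\infty)$ and all $x,y,z\in\K$ with $x\neq z$. It is \emph{$Q$-Ahlfors regular} if some Borel measure gives every $\rho$-ball of radius $r\leq\diam_\rho\K$ a mass comparable to $r^Q$. It is \emph{$Q$-Loewner} if it also supports a $(1,Q)$-Poincar\'e inequality. See \cite{Heinonen} for background. We use the following combination of known results.

\begin{proposition}\label{prop:criterion}
Let $Q>1$, and let $\rho$ be a $Q$-Ahlfors regular metric on $\K$ that is quasisymmetric to the Euclidean metric. Suppose that for every $b\geq1$ there is $M\geq1$ with the following property. Let $L^{-n}\leq r\leq1$ and $x,y\in\K$ with $|x-y|\leq br$. If $g\geq0$ is a function on the level $n$ cells in $I$, and
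\[
\sum_{w\cap\gamma\neq\emptyset}g(w)\geq1
\]
for every curve $\gamma\subseteq\K$ of diameter at most $Mr$ that joins $B(x,r)$ to $B(y,r)$, then $\sum_wg(w)^Q\geq1/M$. Then $(\K,\rho)$ is $Q$-Loewner, and $Q$ is the conformal dimension of $\K$.
\end{proposition}

Indeed, the weights $\diam_\rho(w\cap\K)$, suitably normalized, bound the discrete $Q$-moduli of annuli from above. Together with the assumed lower bound, this gives the combinatorial $Q$-Loewner property \cite[Section 2]{BourdonKleiner}. A $Q$-Ahlfors regular metric in the gauge of such a space is $Q$-Loewner \cite[Section 1.6]{CEB}, and a $Q$-Loewner space has conformal dimension $Q$ \cite{Tyson}. The same reasoning is used in \cite[Section 4]{AEB26}.

\subsection{Harmonic pairs}
Let $D$ be a translated and dilated copy of $\Omega_n$, with $n<\infty$. A \emph{harmonic pair} on $D$ consists of continuous functions $u\in W^{1,p}_{\rm loc}(\R^2)$ and $v\in W^{1,p'}_{\rm loc}(\R^2)$ such that
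\[
\nabla v=\mathbf 1_D\,|\nabla u|^{p-2}J\nabla u.
\]
The values of $u$ in the holes are immaterial. We arrange by truncation that in each hole they lie in the range of $u$ on its boundary. The function $v$ is constant on each hole. We have
\begin{equation}\label{eq:weak}
\int_D|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=0\quad\text{and}\quad\int_D|\nabla v|^{p'-2}\nabla v\cdot\nabla\chi=0
\end{equation}
for compactly supported $\varphi\in W^{1,p}$ and $\chi\in W^{1,p'}$, provided that $\chi$ is constant on each hole. For $r,s>0$, the functions $s^{-1}u(x+r\,\cdot)$ and $r^{p-2}s^{1-p}v(x+r\,\cdot)$ form a harmonic pair on $(D-x)/r$.

For $\xi\in\R^2$, define
\[
W_n(\xi):=\min\Big\{\int_{I\cap\Omega_n}|\nabla u|^p:u(x)-\xi\cdot x\text{ is periodic}\Big\},\qquad a_n:=\max_{|\xi|=1}W_n(\xi).
\]
The function $W_n$ is convex and $p$-homogeneous, and $W_{n+1}\leq W_n$. The minimizer $u_{n,\xi}$ is continuous up to the Lipschitz boundary of $\Omega_n$. Its flux $\mathbf 1_{\Omega_n}|\nabla u_{n,\xi}|^{p-2}\nabla u_{n,\xi}$ is divergence free in the plane. So it belongs to a harmonic pair $(u_{n,\xi},v_{n,\xi})$ with periodic gradients, which we normalize to vanish at $0$. Let $\sigma_n(\xi)$ be the mean of the flux over $I$. Then $v_{n,\xi}(x)-J\sigma_n(\xi)\cdot x$ is periodic, $p\sigma_n(\xi)$ is a subgradient of $W_n$ at $\xi$, and $\xi\cdot\sigma_n(\xi)=W_n(\xi)$.

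\begin{lemma}\label{lem:degree}
Let $u\in W^{1,p}_{\rm loc}(O)$ and $v\in W^{1,p'}_{\rm loc}(O)$ be continuous in an open set $O$, with $\nabla u\wedge\nabla v\geq0$, and let $F=u+iv$. Then $\deg(F,U,w)\geq0$ for every open $U\Subset O$ and every $w\notin F(\partial U)$. If $F=u_{n,\xi}+iv_{n,\xi}$ with $\xi\neq0$, then also $\deg(F,U,w)\leq1$.
\end{lemma}

\begin{proof}
The mollifications $F_s$ converge locally uniformly, and their Jacobians converge in $L^1_{\rm loc}$. The formula $\deg(F_s,U,w)=\int_U\phi(F_s)\det DF_s$, where $\phi$ is a smooth probability density supported near $w$, therefore passes to the limit. This proves the first claim. In the second case, $F$ is a bounded perturbation of a linear map of determinant $W_n(\xi)>0$. It has degree one on a large disk $U'$, and its degree on $U'\setminus\overline U$ is non-negative.
\end{proof}

\section{Slit mappings}\label{sec:slit}

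This section concerns the fixed pattern $\cP$ and linear equations. Its constants depend only on $\cP$.

\subsection{Limit domains}
Let $\Pi$ be the complement of the interiors of the squares in $\cP+\Z^2$. A \emph{limit domain} is either a simple set $V$, or a set $V\cap(z+t\Pi)$ where $t>0$ and the simple set $V$ is a union of squares of the grid $z+t\Z^2$.

Let $A$ be a symmetric positive definite matrix. A continuous function $f=u+iv$ on a limit domain $G$ is \emph{$A$-holomorphic} if $\nabla v=JA\nabla u$ in the interior $G^\circ$ and $v$ is constant on each component of $\partial G$. Then $u+i(\det A)^{-1/2}v$ is holomorphic in the variable $\zeta=A^{-1/2}x$. We refer to this normalization as \emph{conformal coordinates}. At a boundary point $\zeta_0$ with interior angle $\alpha\in(0,2\pi)$, Schwarz reflection gives
\begin{equation}\label{eq:corner}
f=g\big((\zeta-\zeta_0)^{\pi/\alpha}\big),\qquad g\text{ holomorphic near }0.
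\end{equation}
In particular, $u$ has locally finite energy up to the boundary, and it is a weak solution of $\operatorname{div}A\nabla u=0$ with zero conormal derivative. Also, $f$ is constant if it is constant on a boundary segment.

Define the effective matrix $T(A)$ by
\[
\xi\cdot T(A)\xi:=\min\Big\{\int_{I\cap\Pi}\nabla u\cdot A\nabla u:u(x)-\xi\cdot x\text{ is periodic}\Big\}.
\]
The minimizer and its conjugate form the unique $A$-holomorphic function $f_{A,\xi}$ on $\Pi$ such that $f_{A,\xi}(0)=0$ and $\re f_{A,\xi}-\xi\cdot x$ is periodic. It differs by a periodic function from
\[
\omega_{A,\xi}(x):=\xi\cdot x+i\,JT(A)\xi\cdot x.
\]

\subsection{Anisotropy}
Since the pattern has no symmetry, we must prevent anisotropy from building up over the generations. Write $\ecc A:=\lambda_{\max}(A)/\lambda_{\min}(A)$ for the ratio of the eigenvalues.

\begin{lemma}\label{lem:ecc}
There are $c>0$ and $\kappa>1$ such that $\lambda_{\min}(T(A))\geq c\lambda_{\min}(A)$ for all $A$, and $\ecc T(A)<\kappa$ whenever $\ecc A\leq\kappa$.
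\end{lemma}

\begin{proof}
Normalize $\lambda_{\max}(A)=1$. Let $\psi$ be Lipschitz and constant on each hole of $\Pi$, with $\psi-\eta\cdot x$ periodic. For every smooth competitor $u$ we have $\xi\wedge\eta=\int_{I\cap\Pi}\nabla u\wedge\nabla\psi$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dual}
(\xi\wedge\eta)^2\det A\leq(\xi\cdot T(A)\xi)\int_I\nabla\psi\cdot A\nabla\psi.
\end{equation}
Any fixed choice of $\psi$, linear in $\eta$, proves the first claim. Since $T(A)\leq A$, it also gives $\ecc T(A)\leq c^{-1}\ecc A$. It now suffices to find $\kappa_0$ such that $\ecc T(A)<\ecc A$ when $\ecc A\geq\kappa_0$, because then $\kappa=2\kappa_0/c$ works.

Let $A_k$ have eigenvalues $1$ and $\eps_k\to0$, with $A_k\to\theta\otimes\theta$ for a unit vector $\theta$. We show that $\limsup_k\eps_k\ecc T(A_k)<1$. On the torus, let $\beta$ be the conditional expectation of $\mathbf 1_{\R^2\setminus\Pi}$ with respect to the sets invariant under the linear flow in direction $\theta$. Let $\tau<1$ be the area of $\{\beta=0\}$. For $s>0$, the function
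\[
h=(\xi\cdot\theta)\mathbf 1_{\{\beta>s\}}\big(\beta^{-1}\mathbf 1_{\R^2\setminus\Pi}-1\big)
\]
is orthogonal to all invariant functions. It is therefore an $L^2$-limit of derivatives $\partial_\theta\phi$ of smooth periodic functions. On $\Pi$ we have $\xi\cdot\theta+h=(\xi\cdot\theta)\mathbf 1_{\{\beta\leq s\}}$. Testing with $\xi\cdot x+\phi$ and letting $s\to0$ yields
\[
\limsup_k\lambda_{\max}(T(A_k))\leq\tau.
\]
If $\tau=0$, we are done by the first claim.

Suppose $\tau>0$. Then $\theta$ is a rational direction, the lines in this direction that meet the holes cover area $1-\tau$ of the torus, and some open strip in this direction misses the holes. So for $\eta=J\theta$ we may choose $\psi$ to depend only on $J\theta\cdot x$, and then $\partial_\theta\psi=0$.

For $\eta=\theta$, take $\psi=\theta\cdot x+\sum_S\phi_S$, summed over the holes, with $\phi_S$ as follows. If $S$ has center $z$ and side $\ell$, its projections in the directions $\theta$ and $J\theta$ have the same length $2d\leq\sqrt2\,\ell$. Put
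\[
\phi_S(x)=\phi_1(\theta\cdot(x-z))\,\phi_2(J\theta\cdot(x-z)).
\]
Here $\phi_1$ is $1$-Lipschitz, is supported in $[-2d,2d]$, and satisfies $\phi_1(s)=-s$ on $[-d,d]$. The Lipschitz function $\phi_2$ has values in $[0,1]$, equals $1$ on $[-d,d]$, and is supported in a slightly larger interval. The support of $\phi_S$ is within distance $2\ell$ of $z$, so the supports are disjoint because $\cP$ is separated. Thus $\psi$ is constant on each hole. The function $\partial_\theta\psi-1$ has mean zero, is bounded by $1$, and is supported on a set of area at most $1-\tau+o(1)$, where the error is as small as we wish. Hence $\int_I(\partial_\theta\psi)^2\leq2-\tau+o(1)$.

Using linear combinations of these two functions in \eqref{eq:dual}, we obtain $\liminf_k\eps_k^{-1}\lambda_{\min}(T(A_k))\geq1/(2-\tau)$. Therefore $\limsup_k\eps_k\ecc T(A_k)\leq\tau(2-\tau)<1$.
\end{proof}

Fix this $\kappa$, and let $\cA$ be the compact set of matrices with $\lambda_{\max}(A)=1$ and $\ecc A\leq\kappa$. By the H\"older estimates for linear equations, $f_{A,\xi}$ depends continuously on $(A,\xi)$ in the locally uniform topology, and
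\begin{equation}\label{eq:cellbound}
|f_{A,\xi}-\omega_{A,\xi}|\leq C|\xi|\qquad(A\in\cA).
\end{equation}

\subsection{Distortion and a Liouville theorem}

\begin{lemma}\label{lem:koebe}
Let $G\ni0$ be a limit domain and $A\in\cA$. Let $f$ be $A$-holomorphic on $G$ and injective in $G^\circ$, with $f(0)=0$. Then
\[
\sup_{G\cap B(0,2)}|f|\leq C\sup_{G\cap B(0,1/8)}|f|.
\]
\end{lemma}

\begin{proof}
Let $m$ be the supremum on the right. Take $y\in G^\circ\cap B(0,3)$ with $M:=|f(y)|>m$, such that $\im f(y)$ is not one of the countably many values of $\im f$ on $\partial G$. By density, it suffices to bound $M/m$ for such points.

One of the two horizontal rays from $f(y)$ lies in $\{|w|\geq M\}$. Let $\gamma$ be its maximal lift in $G^\circ$ starting at $y$. The lift cannot accumulate at a point of $\partial G$, by the choice of $\im f(y)$. It cannot accumulate at an interior point either, since it could then be continued. So $\gamma$ is unbounded.

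Truncate $\log(|f|/m)/\log(M/m)$ to $[0,1]$ and call the result $\varphi$. Since $f$ is injective and uniformly quasiconformal, $\int_G|\nabla\varphi|^2\leq C/\log(M/m)$. Extend $\varphi$ across each square hole, using disjoint collars of comparable size, and then across $\partial V$ by a bi-Lipschitz reflection. The extension is continuous. By scale invariance, its Dirichlet integral grows by a factor that does not depend on $G$. It equals $1$ on $\gamma$, and it vanishes on a continuum joining $0$ to $\partial B(0,1/8)$. The Loewner property of the plane bounds its Dirichlet integral from below, and this bounds $M/m$.
\end{proof}

The next lemma is a case of the Liouville theorem for periodic equations \cite{AL89}. We include a proof because our domain is perforated.

\begin{lemma}\label{lem:liouville}
If $f$ is $A$-holomorphic on $\Pi$ and $|\re f(x)|=O(|x|^b)$ as $|x|\to\infty$ for some $b<2$, then $f-f_{A,\xi}$ is constant for some $\xi$.
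\end{lemma}

\begin{proof}
Let $u=\re f$. For a coordinate vector $e$, the difference $\Delta_eu=u(\cdot+e)-u$ solves the same conormal problem. The Poincar\'e inequality on two adjacent periods and the Caccioppoli inequality give, for any solution $u$ and all large $R$,
\[
\int_{\Pi\cap B(0,R)}|\Delta_eu|^2\leq C\int_{\Pi\cap B(0,2R)}|\nabla u|^2\leq CR^{-2}\int_{\Pi\cap B(0,4R)}u^2.
\]
It follows that a second difference $w=\Delta_e\Delta_{e'}u$ satisfies $\int_{\Pi\cap B(0,R)}w^2=O(R^{2b-2})$ and $\int_{\Pi\cap B(0,R)}|\nabla w|^2=O(R^{2b-4})$. The second bound makes $w$ constant, and the first makes it zero. Thus each $\Delta_eu$ is a periodic solution, hence constant. So $u-\xi\cdot x$ is periodic for some $\xi$.
\end{proof}

\subsection{Unbounded level sets}

\begin{lemma}\label{lem:level}
There is a finite set $\Theta$ of unit vectors with the following property. Let $A\in\cA$ and $|\xi|=1$, and suppose that $f=f_{A,\xi}$ is injective in $\Pi^\circ$. Suppose that $\re f$ has a constant value $s$ on an unbounded closed connected set $Z\subseteq\Pi$.
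\begin{enumerate}[(a)]
\item We have $\xi\in\Theta$.
\item If every component of $\{\re f=s\}\cap\Pi^\circ$ that meets $Z$ contains a non-degenerate line segment, then $\cP$ has a free mirror.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract $s$ from $f$, and write $\omega=\omega_{A,\xi}$. This is a linear isomorphism, so $f$ is proper. It sends the boundary of each hole onto a non-degenerate horizontal segment, which we call a slit. By the argument principle, $f$ maps $\Pi^\circ$ onto the complement $D$ of the slits. The slits are disjoint and locally finite. By the boundary correspondence for conformal maps, each tip of a slit has one preimage. Each other point of a slit has two preimages, one for each side.

(a) The set $f(Z)$ is an unbounded interval of the imaginary axis, so its relative interior contains an open ray $\mathfrak r$. This ray can meet slits only at their tips. Indeed, suppose that $w\in\mathfrak r$ is any other point of a slit, with preimages $z_+$ and $z_-$ for the upper and lower sides. Then the sets
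\[
Z\cap\big(\{\pm\im(f-w)>0\}\cup\{z_\pm\}\big)
\]
partition $Z$ into two non-empty closed sets, which is impossible.

By compactness, the slits have length at least some $c>0$, uniformly in $A$ and $\xi$. The family of slits is invariant under the translations $\omega(e)$, $e\in\Z^2$, and $\re\omega(e)=\xi\cdot e$. If the subgroup $\xi\cdot\Z^2\subseteq\R$ is dense, or is cyclic with a generator smaller than $c$, then every vertical ray crosses a slit away from its tips. So $\xi\cdot\Z^2$ is cyclic with a generator at least $c$. Only finitely many unit vectors have this property. Note also that $D$ is then invariant under a vertical translation.

(b) We use conformal coordinates and keep the notation $f,\omega,\Pi,D$. Let $h=f^{-1}\colon D\to\Pi^\circ$ and $D^*=\{-\overline w:w\in D\}$. Let $E$ be a component of $i\R\cap D$ that meets $\mathfrak r$. The analytic arc $h(E)$ contains a segment, so it is straight. Let $R_E$ be the reflection in the line containing it. By the identity theorem,
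\begin{equation}\label{eq:schwarz}
h(-\overline w)=R_E(h(w))
\end{equation}
in the component of $D\cap D^*$ that contains $E$. All but countably many horizontal lines lie in $D\cap D^*$. Let $w\to\infty$ along such a line through $E$. Since $h-\omega^{-1}$ is bounded, the linear part of $R_E$ sends $\omega^{-1}(1)$ to its negative. Hence all the arcs $h(E)$ are parallel.

Suppose that $\mathfrak r$ contains a tip of a slit, and let $\alpha$ be the interior angle at its preimage. There the function $g$ in \eqref{eq:corner} has local degree two. The two arcs $h(E)$ that end at this preimage therefore form the angle $\alpha/2\in(0,\pi)$, and they are not parallel. This contradiction shows that $\mathfrak r\subseteq D$. By vertical periodicity, $i\R\subseteq D$.

Thus $E=i\R$, and $h(E)$ is a full line in $\Pi^\circ$. Every point of $D\cap D^*$ can be joined to $E$ through a nearby horizontal line. So \eqref{eq:schwarz} holds throughout $D\cap D^*$, which is dense in $D$. Consequently $R_E(\Pi)=\Pi$. In the original coordinates, $R_E$ is an affine involution that permutes the square holes and fixes a line disjoint from their closures. Its linear part preserves area and maps a square onto a square, so it is orthogonal. The fixed line is a free mirror.
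\end{proof}

\section{Homogenization}\label{sec:hom}

\subsection{Cutoff functions}
The following condition takes the place of the symmetry assumptions that are customary in analysis on carpets.

\begin{definition}\label{def:control}
Let $\Lambda\geq3$. We say that $\Omega_m$ is \emph{$\Lambda$-controlled} if the following hold.
\begin{enumerate}
\item $W_m(\xi)\geq a_m/\kappa$ whenever $|\xi|=1$.
\item The map $X=(u_{m,e_1},u_{m,e_2})$ satisfies $|X(x)-x|\leq\Lambda$ for all $x$.
\item There is a continuous $Y\in W^{1,p'}_{\rm loc}(\R^2;\R^2)$, constant on each hole of $\Omega_m$, such that $Y(x)-x$ is periodic, $|Y(x)-x|\leq\Lambda$, and $\int_I|DY|^{p'}\leq\Lambda a_m^{1-p'}$.
\end{enumerate}
\end{definition}

Note that $\Omega_0$ is $\Lambda$-controlled, with $X=Y=\mathrm{id}$.

\begin{lemma}\label{lem:local}
Let $0\leq j\leq n$, and suppose that $\Omega_{n-j}$ is $\Lambda$-controlled. Let $(u,v)$ be a harmonic pair on $\Omega_n$, let $x\in\Omega_n$, and let $r\geq4\Lambda L^{-j}$. Put $U=B(x,2r)\setminus B(x,r)$ and
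\[
\mathfrak c=a_{n-j}r^{2-p},\qquad\mathcal E(F)=\mathfrak c^{-1}\int_{F\cap\Omega_n}|\nabla u|^p.
\]
Then, with $C=C(\Lambda)$,
\begin{enumerate}[(a)]
\item $\mathcal E(B(x,r))\leq C(\osc_{B(x,2r)\cap\Omega_n}u)^p$;
\item $\osc_{B(x,r)}v\leq C\mathfrak c\,\mathcal E(U)^{1/p'}$;
\item $\osc_{B(x,r)\cap\Omega_n}u\leq C\mathcal E(U)^{1/p}$, provided that $r\leq c_0L^{1-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X,Y$ be the maps for $\Omega_{n-j}$, and let $\eps=L^{-j}$. Take a $C/r$-Lipschitz function $0\leq\eta\leq1$ that equals $1$ on $B(x,4r/3)$ and vanishes outside $B(x,5r/3)$. Put
\[
\varphi(y)=\eta(\eps X(y/\eps)),\qquad\chi(y)=\eta(\eps Y(y/\eps)).
\]
Both functions equal $1$ near $B(x,r)$ and are supported in the interior of $B(x,2r)$. They satisfy
\begin{equation}\label{eq:cutoff}
\int_{\Omega_n}|\nabla\varphi|^p\leq C\mathfrak c,\qquad\int_{\R^2}|\nabla\chi|^{p'}\leq C\mathfrak c^{1-p'}.
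\end{equation}
Testing \eqref{eq:weak} with $\varphi^p(u-u(x))$ gives (a).

Let $\Gamma\subseteq U$ be a Jordan curve surrounding $B(x,r)$. The function that equals $(v-\max_\Gamma v)^+$ inside $\Gamma$ and zero outside is constant on each hole, so it vanishes by \eqref{eq:weak}. The same applies to $-v$. Hence $\osc_{B(x,r)}v\leq\osc_\Gamma v$. Almost every level set in $(0,1)$ of a mollification of $\varphi$ contains such a curve. Mollify $v$ as well, apply the coarea formula, and pass to the limit. This gives
\[
\osc_{B(x,r)}v\leq\int_U|\nabla\varphi||\nabla v|.
\]
Since $|\nabla v|^{p'}=\mathbf 1_{\Omega_n}|\nabla u|^p$, claim (b) follows from \eqref{eq:cutoff} and H\"older's inequality.

For (c), let $V$ be the simple set given by \eqref{eq:simple}. The set $V\cap B(x,r)$ is connected, and $V\cup\{\infty\}$ is a disk or a sphere. So a single component $\Gamma'$ of $\Gamma\cap V$ separates $V\cap B(x,r)$ from $\infty$ in $V$. Every point of $V\setminus B(x,2r)$ is joined to $\infty$ by a ray in that set. Hence the component $O$ of $V\setminus\Gamma'$ containing $x$ lies in $B(x,2r)$. Testing \eqref{eq:weak} with $(\pm u-\max_{\Gamma'}(\pm u))^+\mathbf 1_O$ shows that $\osc_{B(x,r)\cap\Omega_n}u\leq\osc_{\Gamma'}u$. As $\Gamma'$ is connected, the coarea argument applied to $\chi$ gives
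\[
\osc_{B(x,r)\cap\Omega_n}u\leq\int_{U\cap V}|\nabla\chi||\nabla u|.
\]
Finally, $\nabla\chi=0$ on $(U\cap V)\setminus\Omega_n$, so (c) follows from \eqref{eq:cutoff}.
\end{proof}

\subsection{Compactness}
Consider an approximating sequence, together with integers $1\leq j_k\leq n_k$, points $x_k\in\Omega_{n_k}$ and radii $r_k$ such that
\begin{equation}\label{eq:scales}
\eps_k:=L_k^{-j_k}/r_k\to0\quad\text{and}\quad L_k\eps_k\to t\in(0,\infty].
\end{equation}
Put $D_k=(\Omega_{n_k}-x_k)/r_k$ and $G_k=(\Omega_{j_k}-x_k)/r_k$. Along a subsequence, $G_k$ converges locally in the Hausdorff sense to a limit domain $G$. If $t=\infty$, then $G$ is simple by \eqref{eq:simple}. If $t<\infty$, then $G=V\cap(z+t\Pi)$, by \eqref{eq:simple} applied to $\Omega_{j_k-1}$. The sets $D_k$ have the same limit, because they contain the boundaries of all cells of $G_k$. We say that functions $f_k$ converge to $f$ if $f_k(y_k)\to f(y)$ whenever $y_k\in D_k$ and $y_k\to y$.

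\begin{proposition}\label{prop:compact}
In this situation, suppose that $\Omega_{m_k}$ is $\Lambda$-controlled for all $k$, where $m_k=n_k-j_k$. Along a subsequence, $W_{m_k}(\xi)/a_{m_k}\to\xi\cdot A\xi$ for some $A\in\cA$ and all $\xi$. Let $(u_k,v_k)$ be harmonic pairs on $D_k$ that vanish at $0$ and satisfy
\[
\sup_k\frac1{a_{m_k}}\int_{D_k\cap B(0,R)}|\nabla u_k|^{p_k}<\infty\quad\text{for every }R.
\]
Then a subsequence of $f_k=u_k+iv_k/a_{m_k}$ converges to an $A$-holomorphic function $f$ on $G$. The convergence is uniform on compact subsets of $G^\circ$.
\end{proposition}

\begin{proof}
The convex functions $W_{m_k}/a_{m_k}$ subconverge to a $2$-homogeneous function $W$. For $p\leq2$, vectors satisfy $|y+z|^p+|y-z|^p\leq2|y|^p+2|z|^p$. Applying this to the gradients of minimizers and passing to the limit, we get
\[
W(\xi+\eta)+W(\xi-\eta)\leq2W(\xi)+2W(\eta).
\]
Replacing $\xi,\eta$ by $\xi+\eta,\xi-\eta$ gives the reverse inequality. So $W(\xi)=\xi\cdot A\xi$, and $A\in\cA$ by Definition \ref{def:control}(1). Subgradients converge too, so $\sigma_{m_k}(\xi)/a_{m_k}\to A\xi$.

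After rescaling, Lemma \ref{lem:local} applies to $(u_k,v_k)$ at every fixed radius $r<c_0t$ once $k$ is large, and $r^{2-p_k}\to1$. Among $N$ consecutive dyadic annuli around a point, one carries at most a fraction $1/N$ of their total energy. Thus (b) and (c) show that the $f_k$ are asymptotically equicontinuous on bounded subsets of $D_k$. By quasiconvexity they are locally bounded. Hence they subconverge to a continuous function $f$ on $G$, and $\im f$ is constant on each boundary component. By our convention on the values in the holes, the convergence is locally uniform in $G^\circ$. Summing (b) and (c) and letting $k\to\infty$, we also find that
\[
\sum_{z\in r\Z^2\cap F}(\osc_{B(z,r)}f)^2\leq C_F
\]
for every compact $F\subseteq G^\circ$ and all small $r$. Therefore $f\in W^{1,2}_{\rm loc}(G^\circ)$.

It remains to identify the equation. Fix $\xi$. On compact subsets of $G^\circ$, the set $D_k$ eventually agrees with a translate of $\eps_k\Omega_{m_k}$. Let $(\tilde u_k,\tilde v_k)$ be the pair $\eps_k(u_{m_k,\xi},v_{m_k,\xi})(\cdot/\eps_k)$, translated accordingly and normalized to vanish at $0$. By Lemma \ref{lem:local} with $j=0$ and $r=4\Lambda$, the periodic parts of $u_{m_k,\xi}$ and $v_{m_k,\xi}/a_{m_k}$ are uniformly bounded. So
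\[
\tilde u_k+i\tilde v_k/a_{m_k}\longrightarrow\ell_\xi(x):=\xi\cdot x+i\,JA\xi\cdot x
\]
locally uniformly. Where the two domains agree, the Jacobian of $(u_k-\tilde u_k,v_k-\tilde v_k)$ vanishes in the holes. Elsewhere it equals
\[
(\nabla u_k-\nabla\tilde u_k)\cdot\big(|\nabla u_k|^{p-2}\nabla u_k-|\nabla\tilde u_k|^{p-2}\nabla\tilde u_k\big)\geq0.
\]
By Lemma \ref{lem:degree} and uniform convergence, $f-\ell_\xi$ has non-negative degree on every disk compactly contained in $G^\circ$. This holds for every $\xi$.

Almost every $x\in G^\circ$ is the center of circles of radii $r\to0$ on which $f$ differs from its affine approximation by $o(r)$. At such a point, $\det D(f-\ell_\xi)(x)\geq0$ for all $\xi$. Write $\nabla\re f(x)=\eta_1$ and $\nabla\im f(x)=JA\eta_2$. The determinant equals $(\eta_1-\xi)\cdot A(\eta_2-\xi)$. The choice $\xi=(\eta_1+\eta_2)/2$ forces $\eta_1=\eta_2$, as required.
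\end{proof}

\subsection{Control of all generations}

\begin{proposition}\label{prop:control}
There are $\Lambda$, $c_1>0$ and $\delta>0$, depending only on $\cP$, such that for every $\delta$-close triple and every $m\geq0$, the set $\Omega_m$ is $\Lambda$-controlled and $c_1a_m\leq a_{m+1}\leq a_m$.
\end{proposition}

\begin{proof}
We specify $\Lambda$ and $c_1$ below. If no $\delta$ works, there are an approximating sequence and indices $m=m_k$ such that $\Omega_m$ is $\Lambda$-controlled, but either $\Omega_{m+1}$ is not, or $a_{m+1}<c_1a_m$.

Apply Proposition \ref{prop:compact} with $n=m+1$, $j=1$, $x=0$ and $r=1$, so that $G=\Pi$. The pairs $(u_{m+1,\xi},v_{m+1,\xi})$ satisfy its energy bound, because $W_{m+1}\leq W_m$. The real part of any limit differs from $\xi\cdot x$ by a periodic function. Hence
\[
u_{m+1,\xi}+iv_{m+1,\xi}/a_m\longrightarrow f_{A,\xi}.
\]
Comparing periods gives $\sigma_{m+1}(\xi)/a_m\to T(A)\xi$. Thus $W_{m+1}(\xi)/a_m\to\xi\cdot T(A)\xi$, locally uniformly by convexity. By Lemma \ref{lem:ecc}, Definition \ref{def:control}(1) holds for $\Omega_{m+1}$ when $k$ is large. The same lemma gives $a_{m+1}\geq c_1a_m$ with $c_1=c/(2\kappa)$.

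The linear part of $(v_{m+1,e_1},v_{m+1,e_2})/a_m$ converges to the matrix with rows $JT(A)e_i$, whose inverse is bounded uniformly over $A\in\cA$. Let $Y$ be this map followed by the inverse of its linear part. For large $k$, the bound \eqref{eq:cellbound} gives $|X-\mathrm{id}|+|Y-\mathrm{id}|\leq C$, and
\[
\int_I|DY|^{p'}\leq Ca_m^{-p'}a_{m+1}\leq Ca_{m+1}^{1-p'}.
\]
Here $C$ depends only on $\cP$, and not on $\Lambda$. If $\Lambda>C$ was chosen at the start, then $\Omega_{m+1}$ is $\Lambda$-controlled for large $k$, a contradiction.
\end{proof}

From now on $\Lambda$ is fixed, and all triples satisfy the conclusion of Proposition \ref{prop:control}.

\section{Doubling and non-collapsing}\label{sec:blow}

Write $H_n:=u_{n,e_1}$, and for $x\in\Omega_n$ put
\[
S_n(x,r):=\osc_{B(x,r)\cap\Omega_n}H_n.
\]

\subsection{Blow-ups}
Take an approximating sequence, points $x_k\in\Omega_{n_k}$ and radii $L_k^{2-n_k}\leq r_k\leq1$. Along a subsequence there are $j_k$ satisfying \eqref{eq:scales}. Indeed, if $L^{-i}\leq r<L^{1-i}$, take $j=i$ when $L^{-i}/r\to0$, and $j=i+1$ when this ratio has a positive limit.

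Suppose that $s_k>0$ and that $S_{n_k}(x_k,Rr_k)/s_k$ is bounded for each $R$. Rescale $(u_{n_k,e_1},v_{n_k,e_1})$ to a harmonic pair on $D_k$ that vanishes at $0$ and has first component
\[
u_k=s_k^{-1}\big(H_{n_k}(x_k+r_k\,\cdot)-H_{n_k}(x_k)\big).
\]
By Lemma \ref{lem:local}(a), Proposition \ref{prop:compact} applies. We call a resulting limit $f$ a \emph{blow-up at $(x_k,r_k)$}. By Lemma \ref{lem:degree}, it has degree at most one on every open set compactly contained in $G^\circ$. Hence \emph{a blow-up is either constant or injective in $G^\circ$}.

\begin{proposition}\label{prop:doubling}
There are $C_D$ and $\delta>0$ such that, for every $\delta$-close triple,
\[
S_n(x,2r)\leq C_DS_n(x,r)\quad\text{for all }n\geq0,\ x\in\Omega_n\text{ and }r\geq L^{2-n}.
\]
\end{proposition}

\begin{proof}
For $r\geq1$ we have $r\leq S_n(x,r)\leq2r+2\Lambda$, so the claim holds at these radii if $C_D$ is large. Suppose that it fails along an approximating sequence at $(x_k,r_k)$. We choose $r_k$ larger than half the supremum of the radii at which it fails for $x_k$. The inequality then holds at $x_k$ for all radii $r\geq2r_k$. We may therefore form a blow-up $f$ with $s_k=S_{n_k}(x_k,2r_k)$.

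The oscillation of $\re f$ on $G\cap B(0,2)$ is at least $1$, so $f$ is injective in $G^\circ$. On the other hand, $u_k$ oscillates by at most $1/C_D$ on $D_k\cap B(0,1)$. Lemma \ref{lem:local}(a) and (b) give $|f|\leq C/C_D$ on $G\cap B(0,1/8)$, where $C$ does not depend on $C_D$. For large $C_D$, this contradicts Lemma \ref{lem:koebe}.
\end{proof}

In what follows we always take $s_k=S_{n_k}(x_k,r_k)$, which is positive by Proposition \ref{prop:doubling}. With this normalization, blow-ups always exist. They are non-constant, and hence injective in $G^\circ$.

\begin{lemma}\label{lem:periodic}
Suppose that $1\leq i_k\leq n_k-2$ and $L_k^{i_k}\dist(x_k,\R^2\setminus\Omega_{i_k})\to\infty$. Then every blow-up at $(x_k,L_k^{-i_k})$ is, up to translations in the domain and the target, a map $f_{A,\xi}$ on $\Pi$ with $A\in\cA$ and $\xi\neq0$.
\end{lemma}

\begin{proof}
The limit domain is a translate of $\Pi$. We claim that for all large $R$,
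\[
\limsup_{k\to\infty}\frac{S_{n_k}(x_k,2RL_k^{-i_k})}{S_{n_k}(x_k,RL_k^{-i_k})}\leq3.
\]
Otherwise, along a subsequence, the ratio exceeds $3$ at radii $R_k\to\infty$, which we may take to grow as slowly as we wish. A blow-up at $(x_k,R_kL_k^{-i_k})$ is then defined and injective on the whole plane, so it is affine. But then the ratio tends to $2$. This proves the claim. It follows that the real part of a blow-up at $(x_k,L_k^{-i_k})$ is $O(|x|^{\log_23})$, and Lemma \ref{lem:liouville} applies.
\end{proof}

\subsection{Proof of non-collapsing}
This is the only place where we use that $\cP$ has no free mirror. The constant $L^{-L}$ below is merely convenient. What matters is that it does not depend on $n$, $j$ or $\gamma$.

\begin{proposition}\label{prop:noncollapse}
There is $\delta>0$ such that the following holds for every $\delta$-close triple. If $0\leq j\leq n-4$ and $\gamma\subseteq\Omega_n$ is a continuum joining $x$ to $\partial B(x,L^{-j})$, then
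\[
\osc_\gamma H_n\geq L^{-L}S_n(x,L^{-j}).
\]
\end{proposition}

\begin{proof}
Suppose that the claim fails along an approximating sequence, for continua $\gamma_k$ and points $x_k$. Passing to subcontinua, we may assume that $\gamma_k\subseteq B(x_k,L^{-j})$. Let $y_k\in\gamma_k$ and $L^{-j-2}\leq r_k\leq L^{-j-1/2}$. By Proposition \ref{prop:doubling},
\[
\frac{\osc_{\gamma_k}H_n}{S_n(y_k,r_k)}\leq CL^{-L}L^{2\log_2C_D}\longrightarrow0.
\]
So the real part of any blow-up at $(y_k,r_k)$ vanishes on a local Hausdorff limit of the sets $(\gamma_k-y_k)/r_k$. These are continua whose diameters tend to infinity. Hence the component of their limit that contains $0$ is unbounded. We call this component the \emph{trace} of the blow-up.

\emph{Step 1: moving away from the large holes.} Take a blow-up at $(x_k,L^{-j-1/2})$. Its domain is a simple set $V$. If the trace were contained in $\partial V$, the blow-up would be constant on a boundary segment, and hence constant. So the trace meets $V^\circ$, and there are $y_k\in\gamma_k$ and $c>0$ with
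\[
\dist(y_k,\R^2\setminus\Omega_{j+1})\geq cL^{-j-1/2}.
\]
Let $f$ be a blow-up at $(y_k,L^{-j-1})$, with domain $G$ and trace $Z$. By Lemma \ref{lem:periodic}, it is one of the maps $f_{A,\xi}$, up to translations. We will verify the hypothesis of Lemma \ref{lem:level}(b), which gives the desired contradiction.

Fix $z\in Z\cap G^\circ$ and $s>0$ with $B(z,2s)\subseteq G^\circ$. Choose $z_k\in\gamma_k$ with $L^{j+1}(z_k-y_k)\to z$. Let $\gamma_k'$ be the component of $\gamma_k\cap B(z_k,sL^{-j-1})$ containing $z_k$. It reaches the boundary of this square. So the sets $L^{j+1}(\gamma_k'-y_k)$ subconverge to a non-degenerate continuum $Z'$ with $z\in Z'\subseteq Z\cap G^\circ$. It suffices to show that $Z'$ is a line segment.

\emph{Step 2: the direction on the next scale.} Put $\eps=L^{-j-2}$. The points of $\gamma_k'$ are at distance at least $sL\eps/2$ from the holes of $\Omega_{j+2}$. By Lemma \ref{lem:periodic}, every blow-up at $(w_k,\eps)$ with $w_k\in\gamma_k'$ is a map $f_{A',\xi'}$, up to translations. Its trace is unbounded, so $\xi'/|\xi'|\in\Theta$ by Lemma \ref{lem:level}(a). By \eqref{eq:cellbound}, the zero set of its real part lies in a strip perpendicular to $\xi'$ whose width depends only on $\cP$.

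Since the points $w_k$ are arbitrary, we obtain a constant $C_1=C_1(\cP)$ with the following property. For each fixed $R$ and all large $k$, every $w\in\gamma_k'$ has a direction $\theta(w)\in\Theta$ such that
\begin{equation}\label{eq:flat}
|\theta(w)\cdot(y-w)|\leq C_1\eps\quad\text{for all }y\in\gamma_k\text{ with }|y-w|\leq R\eps.
\end{equation}
Let $w,w'\in\gamma_k'$ with $|w-w'|\leq R\eps/2$. There is $y\in\gamma_k$ with $|y-w|=R\eps/2$. By \eqref{eq:flat}, the scalar products of $y-w$ with $\theta(w)$ and $\theta(w')$ are at most $2C_1\eps$ in absolute value. Since $\Theta$ is finite, this forces $\theta(w)=\pm\theta(w')$ when $R$ is large. As $\gamma_k'$ is connected, one direction $\theta$ works in \eqref{eq:flat} for all $w\in\gamma_k'$.

\emph{Step 3: straightness.} Given $w,w'\in\gamma_k'$, take a chain $w=w_0,\dots,w_M=w'$ in $\gamma_k'$ with steps of length at most $R\eps/2$ and with $M$ minimal. By \eqref{eq:flat},
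\[
|\theta\cdot(w'-w)|\leq C_1M\eps.
\]
Put $t_i=\eps^{-1}J\theta\cdot(w_i-w_{i-1})$. Then $|t_i|\leq R/2$, and minimality gives
\[
|t_i+t_{i+1}|\geq R/2-2C_1,\qquad|t_i+t_{i+1}+t_{i+2}|\geq R/2-3C_1.
\]
If $t_i+t_{i+1}$ and $t_{i+1}+t_{i+2}$ had opposite signs, the first inequality and $|t_i|,|t_{i+2}|\leq R/2$ would give $|t_i+t_{i+1}+t_{i+2}|\leq2C_1$. This is impossible for $R>10C_1$. So all the sums $t_i+t_{i+1}$ have the same sign, and $M\leq C(1+|w'-w|/(R\eps))$. We conclude that
\[
|\theta\cdot(w'-w)|\leq C\eps+\frac CR|w'-w|\qquad(w,w'\in\gamma_k').
\]
Multiply by $L^{j+1}$ and let $k\to\infty$. For every large $R$ we get some $\theta\in\Theta$ with $|\theta\cdot(w'-w)|\leq C|w'-w|/R$ for all $w,w'\in Z'$. Letting $R\to\infty$ shows that $Z'$ lies in a line.
\end{proof}

\section{Attainment of conformal dimension}\label{sec:attain}

Fix $\delta$ so that Propositions \ref{prop:control}, \ref{prop:doubling} and \ref{prop:noncollapse} hold. Choose $L_0\geq\max\{20,1/\delta,4\Lambda/c_0\}$ with $c_1L_0^\delta>1$. Let $L\geq L_0$ and $\cP'$ be as in Theorem \ref{thm:main}. In this section, the constants in $\lesssim$ and $\asymp$ may depend on $\cP'$ and $L$, but not on the levels $n$ and $j$.

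\subsection{The critical exponent}
Let $p\in[2-\delta,2]$, $0\leq j<n$ and $r=L^{-j}$. Apply Lemma \ref{lem:local}(c), with $j+1$ in place of $j$, to squares of radius $c_0r$. Chaining such squares along short curves gives
\begin{equation}\label{eq:osc}
\big(\osc_{B(x,5r)\cap\Omega_n}u\big)^p\lesssim\frac1{a_{n-j}r^{2-p}}\int_{B(x,20r)\cap\Omega_n}|\nabla u|^p
\end{equation}
for every harmonic pair on $\Omega_n$ and every $x\in\Omega_n$, uniformly in $p$. The next proof uses an analogue of the resistance estimate of Barlow and Bass \cite{BarlowBass}.

\begin{lemma}\label{lem:Q}
There is $Q\in(2-\delta,2)$ such that, for $p=Q$,
\begin{equation}\label{eq:critical}
a_n\asymp L^{-n(2-Q)}\qquad(n\geq0).
\end{equation}
Moreover, $(2-Q)\log L$ lies between two positive constants that depend only on $\cP$.
\end{lemma}

\begin{proof}
Let $n,n'>j$, $r=L^{-j}$ and $u=u_{n,\xi}$. For each vertex $z$ of a level $j$ cell, take the cutoff $\varphi_z$ from the proof of Lemma \ref{lem:local}, for the set $\Omega_{n'}$, the index $j+1$ and the square $B(z,r)$. We choose these functions equivariantly under $\Z^2$. On $\Omega_{n'}$ we have $\sum_z\varphi_z\geq1$, and
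\[
\tilde u=\sum_zu(z)\varphi_z\Big/\sum_z\varphi_z
\]
is a competitor for $W_{n'}(\xi)$. By \eqref{eq:cutoff}, its energy in a level $j$ cell with vertex $z$ is at most a constant times $a_{n'-j}r^{2-p}(\osc_{B(z,5r)\cap\Omega_n}u)^p$. Summing over the cells in $I$ and using \eqref{eq:osc}, we obtain
\[
a_{n'}/a_{n'-j}\lesssim a_n/a_{n-j}.
\]
By symmetry the two sides are comparable. The choice $n'=j+1$ gives $a_n\asymp a_ja_{n-j}$, uniformly in $p$.

Hence $\lambda(p):=\lim_na_n^{1/n}$ exists and $a_n\asymp\lambda(p)^n$, uniformly in $p$. For fixed $n$, the number $a_n$ is continuous in $p$. Upper semicontinuity follows by using smooth competitors, and lower semicontinuity follows from weak compactness. So $\lambda$ is continuous, being a uniform limit of continuous functions. Proposition \ref{prop:control} and the linear competitors give
\[
c_1\leq\lambda(p)\leq|I\cap\Omega_1|\leq1-c(\cP).
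\]
Thus $L^{2-p}\lambda(p)$ is less than $1$ at $p=2$ and greater than $1$ at $p=2-\delta$. Choose $Q$ with $L^{2-Q}\lambda(Q)=1$. Both claims follow.
\end{proof}

\subsection{The metric}
From now on $p=Q$.

\begin{proposition}\label{prop:metric}
There is a $Q$-Ahlfors regular metric on $\K$ that is quasisymmetric to the Euclidean metric.
\end{proposition}

\begin{proof}
Consider the periodic measures $\nu_n=a_n^{-1}\mathbf 1_{\Omega_n}|\nabla H_n|^Q\,dx$. They satisfy $1/\kappa\leq\nu_n(I)\leq1$. By \eqref{eq:critical}, we have $a_{n-j}L^{-j(2-Q)}\asymp a_n$. So Lemma \ref{lem:local}(a), the estimate \eqref{eq:osc} and Proposition \ref{prop:doubling} give
\[
S_n(x,r)^Q\asymp\nu_n(B(x,r))\qquad(x\in\Omega_n,\ L^{4-n}\leq r\leq8).
\]
Pass to a subsequence along which $\nu_n$ converges weakly to a measure $\nu$. This measure is non-zero, periodic and supported in $\Omega_\infty$. For $x\in\Omega_\infty$ and $0<r\leq2$, Proposition \ref{prop:doubling} yields
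\begin{equation}\label{eq:nu}
\nu(B(x,2r))\lesssim\liminf_nS_n(x,r)^Q\leq\limsup_nS_n(x,r)^Q\lesssim\nu(B(x,r)).
\end{equation}
Thus $\nu$ is doubling on the connected set $\Omega_\infty$. Consequently, there are $\alpha,\beta>0$ with
\begin{equation}\label{eq:growth}
(r/R)^\beta\lesssim\frac{\nu(B(x,r))}{\nu(B(x,R))}\lesssim(r/R)^\alpha\qquad(x\in\Omega_\infty,\ 0<r\leq R\leq2).
\end{equation}
By \eqref{eq:nu} and \eqref{eq:growth}, a further subsequence of $H_n$ converges uniformly on $\K$ to a continuous function $H$. Define $\rho$ by \eqref{eq:rho}. The triangle inequality holds because the union of two intersecting continua is a continuum.

Let $x,y\in\K$ be distinct. Quasiconvexity of $\K$ and \eqref{eq:nu} bound $\rho(x,y)$ from above. For a lower bound, let $\gamma\subseteq\K$ be any continuum containing $x$ and $y$. It lies in every $\Omega_n$, so Proposition \ref{prop:noncollapse} applies with $L^{-j}\asymp|x-y|$. Letting $n\to\infty$ and using \eqref{eq:nu} again, we arrive at
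\begin{equation}\label{eq:DS}
\rho(x,y)\asymp\nu(B(x,|x-y|))^{1/Q}.
\end{equation}

The conclusion now follows as for the metrics of David and Semmes \cite{DavidSemmes}. By \eqref{eq:growth} and \eqref{eq:DS}, $\rho$ is a metric quasisymmetric to the Euclidean one. Each $\rho$-ball of radius $s\leq\diam_\rho\K$ lies between two sets $\K\cap B(x,r)$ of comparable radii with $\nu(B(x,r))\asymp s^Q$. Finally, $\nu(\K\cap B(x,r))\asymp\nu(B(x,r))$ for $x\in\K$ and $r\leq2$. Indeed, $I\cap B(x,r)$ contains a cell of comparable size, and this cell contains a square of comparable size centered at a vertex of one of its largest holes. So $\nu|_\K$ is $Q$-Ahlfors regular for $\rho$.
\end{proof}

\subsection{Proof of the attainment}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In view of Lemma \ref{lem:Q} and Proposition \ref{prop:metric}, it remains to verify the modulus bound in Proposition \ref{prop:criterion}. Let $b,x,y,r,n$ and $g$ be as there, with $M$ large. Choose $j$ so that $s=L^{-j}$ satisfies $s\leq r/4<Ls$. There is a chain of at most $C(b)$ level $j$ cells in $I$ from $x$ to $y$, in which consecutive cells share a side. If $n\leq j$, the boundaries of these cells contain a curve that joins the two balls and meets a bounded number of level $n$ cells, and the bound follows. So assume $n>j$.

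Let $g^*(w)$ be the sum of $g$ over the level $n$ cells in $I$ that meet $w$. Then $\|g^*\|_{\ell^Q}\leq9\|g\|_{\ell^Q}$. Consider an axis-parallel rectangle $F\subseteq I\cap\Omega_{j+1}$ of width $c_0s$ and length $s$ or $2s$. We claim that its short sides are joined by a continuum $\gamma_F\subseteq F\cap\Omega_n$ with
\begin{equation}\label{eq:crossing}
\sum_{w\cap\gamma_F\neq\emptyset}g^*(w)\lesssim\|g\|_{\ell^Q}.
\end{equation}
Let $\eps=L^{-j-1}$, let $Y$ be the map of Definition \ref{def:control} for $\Omega_{n-j-1}$, and let $\psi$ be the component of $\eps Y(\cdot/\eps)$ in the direction of the short sides of $F$. It differs from the corresponding coordinate by at most $c_0s/4$. So for all $t$ in an interval of length $c_0s/2$, the set $F\cap\{\psi=t\}$ separates the long sides, and it contains a continuum joining the short sides. For all but finitely many $t$, this continuum lies in $\Omega_n$. Since $Q'>2$, Morrey's inequality on each level $n$ cell and \eqref{eq:critical} give
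\[
\sum_{w\cap F\neq\emptyset}(\osc_w\psi)^{Q'}\lesssim L^{-n(Q'-2)}s^2a_{n-j}^{1-Q'}\asymp s^{Q'}.
\]
By H\"older's inequality,
\[
\int_\R\ \sum_{w\cap F\cap\{\psi=t\}\neq\emptyset}g^*(w)\,dt\leq\sum_{w\cap F\neq\emptyset}g^*(w)\osc_w\psi\lesssim s\|g\|_{\ell^Q}.
\]
A suitable choice of $t$ proves \eqref{eq:crossing}.

In each cell of the chain, take the four rectangles of width $c_0s$ along its sides. For each pair of consecutive cells, take one such rectangle along a long side of their union. All these rectangles lie in $\Omega_{j+1}$, by the choice of $c_0$. A horizontal and a vertical crossing of the same corner square must intersect. Hence the union of the continua $\gamma_F$ is connected. The boundaries of the level $n$ cells in $I$ that meet this union contain a curve in $\K$ from $B(x,r)$ to $B(y,r)$, of diameter at most $C(b)r$. By \eqref{eq:crossing}, the sum of $g$ along this curve is at most $C(b)\|g\|_{\ell^Q}$. This sum is at least $1$, so $\|g\|_{\ell^Q}\geq1/C(b)$.
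\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Label the squares, and parametrize a pattern by their lower left corners and side lengths. The separated patterns form a non-empty bounded open semialgebraic set $\mathcal U\subseteq\R^{3N}$. The $L$-adic ones are the points of $\mathcal U\cap L^{-1}\Z^{3N}$.

Suppose that a pattern has a free mirror and that its side lengths are all different. The reflection is horizontal, vertical or diagonal, and it maps each square to one of its own integer translates. If $(d_1,d_2)$ is the difference of the first two centers, then one of $2d_1$, $2d_2$, $d_1+d_2$, $d_1-d_2$ is an integer. So the patterns with a free mirror lie in a finite union $\mathcal H$ of hyperplanes.

Let $\mathcal C\subseteq\mathcal U\setminus\mathcal H$ be a finite union of closed cubes. Finitely many of the neighborhoods given by Theorem \ref{thm:main} cover $\mathcal C$. So for large $L$, the conclusion holds for all $L$-adic patterns in $\mathcal C$. Their proportion tends to $|\mathcal C|/|\mathcal U|$, which can be made arbitrarily close to $1$.
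\end{proof}

\subsection{Concluding remarks}

\begin{remark}
The Euclidean metric is not optimal for the carpets in Theorem \ref{thm:main}. If it were, Proposition \ref{prop:criterion} would make $\K$ a Loewner subset of the plane of dimension in $(1,2)$, which is ruled out by Cheeger's non-embedding theorem \cite{Cheeger}; see \cite[Section 1]{CEB}. Thus $Q$ is strictly smaller than the Hausdorff dimension of $\K$.
\end{remark}

\begin{remark}
Beyond disjointness of the squares, separation is used only in Lemma \ref{lem:ecc}. The absence of a free mirror is used only in Proposition \ref{prop:noncollapse}. We do not prove that a free mirror prevents attainment in general, although this is what happens for the standard carpet \cite{CJQ,WWZ}. The threshold $L_0$ comes from compactness and is not explicit. Our use of conjugate functions is specific to the plane, and the argument says nothing about the Menger sponge.
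\end{remark}

\end{document}
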